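\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,slashed}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[linktocpage=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ft}{\mathbf{f}_{\mathrm{tan}}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\gt}{\mathbf{g}_{\mathrm{tan}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
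\newcommand{\sD}{\slashed{D}}
\newcommand{\sA}{\slashed{A}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Scattering from infinity for the Maxwell Klein Gordon equations in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every square integrable radiation field at future null infinity is attained by a global finite energy solution of the massless Maxwell Klein Gordon equations on $\BR^{1+3}$. No smallness, decay, smoothness or compatibility condition is imposed. The hypothesis is also necessary, since we prove that every finite energy solution has a square integrable radiation field. For scattering data normalized at timelike infinity, as in the works of He and of Dai, Mei, Wei and Yang, we prove existence under a scale invariant condition that involves only the derivatives occurring in the energy. We also show that uniqueness of scattering states and asymptotic completeness hold on dense $G_\delta$ subsets of the energy spaces. The proof uses the energy flux through light cones, parallel transport along null rays, a fixed point argument for the phase of the scalar field, and a relative energy estimate.
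\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the problem of solving the massless Maxwell Klein Gordon (MKG) equations backwards from null infinity. The unknowns are a complex function $\phi$ and a real one form $A$ on $\BR^{1+3}$, and the equations are
\begin{equation}\label{eq:mkg}
D^\mu D_\mu\phi=0,\qquad \partial^\nu F_{\mu\nu}=J_\mu:=\Im(\phi\overline{D_\mu\phi}).
\end{equation}
Here $D_\mu=\partial_\mu+iA_\mu$, $F=dA$, and the metric is $m=\operatorname{diag}(-1,1,1,1)$. The system is invariant under the gauge transformations $(\phi,A)\to(e^{i\chi}\phi,A-d\chi)$. Let $E_j=F_{0j}$ and let $B$ be the magnetic field. The conserved energy is
\[
\cE=\tfrac12\norm{\ff(t)}_{L^2(\BR^3)}^2,\qquad \ff=(D_0\phi,\dots,D_3\phi,E,B).
\]

In \cite{He}, He formulated for \eqref{eq:mkg} the three basic problems of scattering theory:
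\begin{itemize}
\item[(i)] \emph{existence of scattering states}, that is, whether each radiation field comes from a solution;
\item[(ii)] \emph{uniqueness of scattering states}, that is, whether it comes from only one;
\item[(iii)] \emph{asymptotic completeness}, that is, whether all solutions arise in this way.
\end{itemize}
The main theorem of \cite{He} solves (i) for radiation fields that are small in a weighted $C^7$ norm and decay like $\abs{t-r}^{-\gamma}$ with $\gamma>1/2$. Dai--Mei--Wei--Yang \cite{DMWY} removed the smallness for rapidly decaying data, and Dai--Yang \cite{DY} lowered the decay to a weighted $L^2$ version of $\gamma>0$. Both of these works use at least six angular derivatives of the Maxwell radiation field.

For the linear wave equation the natural setting is the energy space, on which the radiation field is a unitary map onto $L^2(\BR\times\BS^2)$ by a theorem of Friedlander \cite{Fr}. We solve (i) for MKG in this setting, for all data. In the same setting we solve (ii) and (iii) for generic data.

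\subsection{Statement of the main results}

Let $r=\abs x$, $\omega=x/r$, $u=t-r$ and $v=t+r$. Let $L=\partial_t+\partial_r$, $\Lb=\partial_t-\partial_r$, and let $e_1,e_2$ be an orthonormal frame tangent to the spheres. We write $\sD\phi$ and $\sA$ for the components of $D\phi$ and $A$ along $e_1,e_2$, and
\[
\alpha_B=F(L,e_B),\quad \ab_B=F(\Lb,e_B),\quad \rho=F(\partial_t,\partial_r),\quad \sigma=F(e_1,e_2),\qquad
\ft=(D_L\phi,\sD\phi,\alpha,\rho,\sigma).
\]
By means of this frame, tangential one forms are regarded as one forms on the unit sphere.

\subsubsection{Finite energy solutions}

Let $\cD$ be the set of all Cauchy data $(A,E,\phi,\phi_1)$ on $\BR^3$ with
\begin{equation}\label{eq:data}
A\in\dot H^1,\quad \dv A=0,\quad \phi\in L^6,\quad E,\ \phi_1,\ (\nabla+iA)\phi\in L^2,\quad \dv E=\Im(\phi\overline{\phi_1}).
\end{equation}
Here $\phi_1$ stands for $D_0\phi$. The data are determined by $\ff(0)$, and the $L^2$ distance between the fields $\ff(0)$ makes $\cD$ a complete metric space. Each element of $\cD$ generates a global solution in the Coulomb gauge, with $\ff\in C(\BR;L^2)$ and constant energy (Proposition~\ref{prop:cauchy}). We use the same letter $S$ for the data and for the solution. The total charge need not be defined in this class.

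\subsubsection{The radiation field}

The phase of $\phi$ has to be measured in some frame. We transport a frame from the origin along the time axis and then along outgoing null rays. This leads to the function
\begin{equation}\label{eq:Theta}
\Theta(t,r\omega)=\int_0^{u}A_0(s,0)\,ds+\int_0^rA_L(u+s,s\omega)\,ds,\qquad u=t-r.
\end{equation}
It is well defined for every $S\in\cD$, see Subsection~\ref{subsec:phases}. We call $(e^{i\Theta}\phi,A-d\Theta)$ the \emph{outgoing gauge}. Up to a constant phase, it does not depend on the gauge from which one starts. Let $\cH$ be the space of pairs $X=(\Pi,\Lambda)\in L^2(\BR\times\BS^2)$, where $\Pi$ is a complex function and $\Lambda$ is a real one form on $\BS^2$. Define $X_t\in\cH$ by
\begin{equation}\label{eq:Xt}
X_t(u,\omega)=\frac r2\bigl(e^{i\Theta}D_{\Lb}\phi,\ \ab\bigr)(t,r\omega)\quad\text{for } r=t-u>0,
\end{equation}
and by $X_t=0$ for $u\geq t$. We say that a solution \emph{scatters to} $X\in\cH$ if
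\[
\norm{X_t-X}_{\cH}+\norm{\ft(t)}_{L^2(\BR^3)}\to0\quad\text{as }t\to\infty.
\]
This describes all components of $\ff$ asymptotically in the energy norm.

\subsubsection{Statement of the theorems}

\begin{thm}[Main theorem]\label{thm:main}
\begin{itemize}
\item[]
\item[(a)] For every $S\in\cD$, the fields $X_t$ converge weakly in $\cH$ as $t\to\infty$. The limit $\cR(S)$ satisfies $\norm{\cR(S)}_{\cH}^2\leq\cE(S)$, with equality if and only if $S$ scatters.
\item[(b)] For every $X\in\cH$ there exists $S\in\cD$ that scatters to $X$. The set of all such $S$ is compact.
\end{itemize}
In particular, the range of $\cR$ is exactly $\cH$.
\end{thm}

In \cite{He,DMWY,DY} one prescribes the limit of $r\phi$ itself, and its phase is in effect normalized at timelike infinity. To treat data of this kind we use the \emph{radial gauge} $(\hat\phi,\hat A)=(e^{i\hat\Theta}\phi,A-d\hat\Theta)$, where
\begin{equation}\label{eq:Thetahat}
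\hat\Theta(t,r\omega)=\int_0^tA_0(s,0)\,ds+\int_0^rA_r(t,s\omega)\,ds.
\end{equation}
Let $\hat X_t$ be given by \eqref{eq:Xt} with $\hat\Theta$ in place of $\Theta$.

\begin{thm}\label{thm:timelike}
Let $Y=(\Phi,\mathcal A)$ consist of a complex function and a real one form on $\BS^2$, depending on $u\in\BR$. Assume that $\partial_uY\in\cH$, that $Y(u)\to0$ in $L^2(\BS^2)$ as $u\to+\infty$, and that
\begin{equation}\label{eq:dini}
\sum_{k\geq0}2^{k/2}\norm{\partial_uY}_{L^2(u>2^k)}<\infty.
\end{equation}
Then there is a scattering solution $S\in\cD$ such that, as $t\to\infty$, we have $\hat X_t\to\partial_uY$ in $\cH$ and
\[
r\,(\hat\phi,\hat{\sA})(t,r\omega)\big|_{r=t-u}\to Y(u,\omega)\quad\text{in }L^2(\BS^2),\text{ locally uniformly in }u.
\]
\end{thm}

Condition \eqref{eq:dini} is invariant under the scaling of \eqref{eq:mkg}. It holds if $\jb u^{1/2+\delta}\partial_uY\in L^2(u>0)$ for some $\delta>0$, which is the lowest order part of the norm in \cite{DY}. It is the weakest condition on the dyadic $L^2$ norms of $\partial_uY$ that forces $Y$ to have a limit at timelike infinity.

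We turn to (ii) and (iii). Call a smooth solution, in any gauge, \emph{regular} if it has finite energy, $\phi(t)\in L^6$ for all $t$, it scatters, and for some $0<\kappa\leq1$ and every $U$ it satisfies
\begin{equation}\label{eq:regular}
\abs{\ff}\leq C_U\jb v^{-1}\jb u^{-1-\kappa},\qquad \abs{\ft}\leq C_U\jb v^{-3/2-\kappa}\jb u^{-1}\qquad\text{in }\{u\geq-U\}.
\end{equation}

\begin{thm}\label{thm:generic}
\begin{itemize}
\item[]
\item[(a)] If a regular solution scatters to $X$, then exactly one element of $\cD$ scatters to $X$. It has the same fields $(e^{i\Theta}D\phi,F)$ as the regular solution.
\item[(b)] There are dense $G_\delta$ sets $\cD_*\subset\cD$ and $\cH_*\subset\cH$ with the following properties. Each $S\in\cD_*$ scatters, no other element of $\cD$ scatters to $\cR(S)$, and $\cR:\cD_*\to\cH_*$ is a homeomorphism.
\end{itemize}
\end{thm}

Intersecting $\cD_*$ with its time reverse, one obtains a scattering operator from past to future null infinity. It is a norm preserving homeomorphism between dense $G_\delta$ subsets of $\cH$.

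\begin{rem}
The data $(\Phi,\mathcal A_\mu)$ of \cite{He} are functions of $(q,\omega)$ with $q=-u$. They prescribe, in the Lorenz gauge,
\[
r\phi\sim e^{-i\frac{\mathbf q}{4\pi}\ln r}\Phi,\qquad r\sA\sim\slashed{\mathcal A}+\chi_{in}(q)\nabla_\omega\lambda,\qquad
\lambda=-\frac1{4\pi}\iint\ln(1-\omega\cdot\omega')\,\Im(\Phi\overline{\partial_q\Phi})(q,\omega')\,dq\,d\omega',
\]
where $\mathbf q$ is the charge and the cutoff $\chi_{in}$ equals $1$ for $q\leq-1$. The gauge function $\frac{\mathbf q}{4\pi}\ln r+\lambda$ turns these into $Y=(e^{i\lambda}\Phi,\slashed{\mathcal A}+(\chi_{in}-1)\nabla_\omega\lambda)$. Theorem~\ref{thm:timelike} applies to this $Y$ for data of any size and for every $\gamma>0$. Our solutions can be put in the Lorenz gauge by solving $\Box\chi=\partial^\mu A_\mu$, whose right-hand side belongs to $L^\infty_tL^3_x$.
\end{rem}

\begin{rem}
We do not prove that one can take $\cD_*=\cD$ and $\cH_*=\cH$, and we do not know whether this is true. Our solutions have only the regularity of the energy space, so the pointwise bounds that \cite{He,DMWY,DY} obtain under their stronger hypotheses are not part of our conclusion. The existence theorems of \cite{DMWY,DY} also allow the energy of the data to diverge as $u\to-\infty$. Such data are covered here only after truncation to $\{u>U_*\}$, with $U_*$ arbitrary.
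\end{rem}

\subsection{Related works}

Global existence for \eqref{eq:mkg} is due to Eardley--Moncrief \cite{EM} for smooth data, to Klainerman--Machedon \cite{KM} in the energy class, and to Keel--Roy--Tao \cite{KRT} below it. Decay for data in weighted spaces was proved by Choquet-Bruhat--Christodoulou \cite{CBC}, Lindblad--Sterbenz \cite{LS} and Yang--Yu \cite{YY}, among others. The asymptotics in the Lorenz gauge were found by Candy--Kauffman--Lindblad \cite{CKL}. Nicolas--Taujanskas \cite{NT} solved the equations for finite energy data on the Einstein cylinder, and deduced that the corresponding chargeless solutions on Minkowski space extend through null infinity. The energy on the cylinder corresponds to the conformal energy on $\BR^3$, which carries the weight $\jb x^2$.

For the backward problem, the closest results are \cite{He,DMWY,DY}. The last two also prove uniqueness among solutions whose higher order weighted norms converge at null infinity. The method of \cite{He} goes back to Lindblad--Schlue \cite{LV}, and Chen \cite{Chen} treated the massive system. For the cubic wave equation, Baez--Segal--Zhou \cite{BSZ} constructed a scattering operator by the conformal method.

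We borrow several tools. Solving a characteristic problem by energy estimates and compactness is an idea of H\"ormander \cite{Ho}. Lemma~\ref{lem:conformal} is the conformal method of \cite{CBC}. The multiplier in Lemma~\ref{lem:tail} is a cutoff version of the case $p=0$ of the $r^p$ multipliers of Dafermos--Rodnianski \cite{DR}. Truncations of data that respect Gauss's law are used by Oh--Tataru \cite{OT}. Section~\ref{sec:unique} follows the relative energy method of C.~Dafermos \cite{Da}.

\subsection{Sketch of the proof}

\subsubsection{The difficulty}

The energy is supercritical at large scales. It allows $\phi$ and $A$ to decay almost as slowly as $r^{-1/2}$, so neither $r\phi$ nor $rA_L$ is controlled at null infinity. We therefore do not treat the solution as a perturbation of an explicit one. Instead we take limits of exact smooth solutions, using only estimates that are uniform in the energy.

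\subsubsection{Transport to null infinity}

In the outgoing gauge, $X_t$ satisfies a transport equation along the cones $u=\text{const}$. After testing with a smooth function, the error terms are bounded by the energy flux and Hardy's inequality, with no room to spare. The missing smallness comes from the flux of $(D_L\phi,\alpha)$ at large $r$. This part of the flux changes little from one cone to another. Hence it is small on all cones as soon as the full flux is small on one of them. Taking that cone near spatial infinity gives Theorem~\ref{thm:main}(a). Taking it near timelike infinity shows that solutions form a precompact set whenever their radiation fields do.

\subsubsection{The phase}

We prescribe Cauchy data at a large time $T$. The phase of $X_T$ differs from that of the data by the integral of $\rho$ over a triangle of size $T$. This integral is large and depends on the solution. Its angular gradient, however, is $O(T^{1/2})$, while the data can absorb a phase with gradient $o(T^{3/4})$ at negligible cost in energy. Schauder's theorem then produces data with the correct phase. Under \eqref{eq:dini} the integral converges as $T\to\infty$, which leads to Theorem~\ref{thm:timelike}.

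\subsubsection{Uniqueness and completeness}

A relative energy estimate gives stability at regular solutions. These are dense, and Theorem~\ref{thm:generic} follows by semicontinuity.

\section{Preliminaries}

\subsection{Notation and conventions}

We write $a\lesssim b$ if $a\leq Cb$, and $\jb a=(1+a^2)^{1/2}$. The norm of $L^2(\BS^2)$ is $\norm{\cdot}_\omega$. The gradient, rotated gradient and divergence on the unit sphere are $\nabla_\omega$, ${}^*\nabla_\omega$ and $\dv_\omega$. The outgoing cone $C_u=\{t-r=u\}$ is parametrized by $(r,\omega)$, so that $L=\partial_r$ on it. We set $\norm h_{C_u}^2=\int_0^\infty\norm{h}_\omega^2\,dr$.

Writing \eqref{eq:mkg} and $dF=0$ in the null frame gives
\begin{align}
D_LD_{\Lb}(r\phi)&=\dv_\omega\sD\phi+ir\sA\cdot\sD\phi-ir\rho\phi,\label{eq:null1}\\
L(r\ab)&=\nabla_\omega\rho-{}^*\nabla_\omega\sigma+r\slashed J,\label{eq:null2}\\
L\int_{\BS^2}r^2\rho\,d\omega&=\int_{\BS^2}r^2J_L\,d\omega.\label{eq:null3}
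\end{align}
Integrating \eqref{eq:null3} twice along $C_u$ we find
\begin{equation}\label{eq:mean}
\int_0^R\Bigl|\int_{\BS^2}\rho\,d\omega\Bigr|\,dr\leq\int_0^R\!\!\int_{\BS^2}r\abs{J_L}\,d\omega\,dr.
\end{equation}
For a smooth solution in the outgoing gauge, $A_L=0$ everywhere and $A_0=0$ on the axis. Hence
\begin{equation}\label{eq:outgoing}
r\sA=\int_0^rs\alpha\,ds,\qquad A_{\Lb}=-2\int_0^r\rho\,ds\qquad\text{along }C_u.
\end{equation}
Similarly, in the radial gauge $\hat A_r=0$ and
\begin{equation}\label{eq:radial}
r\hat{\sA}=\frac12\int_0^rs(\alpha-\ab)\,ds\qquad\text{along }t=\text{const}.
\end{equation}

\subsection{Energy and Hardy inequalities}

The energy momentum tensor
\[
Q_{\mu\nu}=\Re(D_\mu\phi\overline{D_\nu\phi})-\tfrac12m_{\mu\nu}D^\gamma\phi\overline{D_\gamma\phi}+F_{\mu\gamma}F_\nu{}^\gamma-\tfrac14m_{\mu\nu}F_{\gamma\delta}F^{\gamma\delta}
\]
of a smooth solution is divergence free. Its components satisfy
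\[
Q_{00}=\tfrac12\abs\ff^2,\quad Q(L,\partial_t)=\tfrac12\abs{\ft}^2,\quad Q(L,L)=\abs{D_L\phi}^2+\abs\alpha^2,\quad Q(L,\Lb)=\abs{\sD\phi}^2+\rho^2+\sigma^2.
\]
The energy identity inside $C_u$ reads
\begin{equation}\label{eq:flux}
\int_0^{t-u}\norm{r\ft}_\omega^2\,dr=\int_{\abs x<t-u}\abs{\ff(t)}^2\,dx,\qquad\text{so that}\qquad\norm{r\ft}_{C_u}^2\leq2\cE.
\end{equation}
Decomposing $Q_{00}$ in the null frame we also have
\begin{equation}\label{eq:split}
\tfrac14\norm{\ft(t)}_{L^2}^2\leq\cE-\norm{X_t}_{\cH}^2\leq\tfrac12\norm{\ft(t)}_{L^2}^2.
\end{equation}

Since $\abs{\nabla\abs\phi}\leq\abs{(\nabla+iA)\phi}$, the Sobolev, Hardy and trace inequalities give, for $\phi\in L^6(\BR^3)$,
\begin{equation}\label{eq:sobolev}
\norm\phi_{L^6}+\sup_y\norm{\abs{x-y}^{-1}\phi}_{L^2}+\sup_rr^{1/2}\norm{\phi(r\,\cdot)}_\omega\lesssim\norm{(\nabla+iA)\phi}_{L^2}.
\end{equation}
We use two one dimensional Hardy inequalities, valid for $0\leq r_0<r_1$:
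\begin{equation}\label{eq:hardy}
\int_{r_0}^{r_1}\abs f^2dr\leq2r_1\abs{f(r_1)}^2+4\int_{r_0}^{r_1}r^2\abs{f'}^2dr,\qquad
\int_{r_0}^\infty\Bigl|\frac1r\int_{r_0}^rg\,ds\Bigr|^2dr\leq4\int_{r_0}^\infty\abs g^2dr.
\end{equation}
The first holds with $r_1=\infty$ and no boundary term if $f\to0$ at infinity. By \eqref{eq:sobolev} this applies to $f=\norm\phi_\omega$ on $C_u$, for which $\abs{f'}\leq\norm{D_L\phi}_\omega$.

\subsection{The Cauchy problem in the energy space}

The following is the only deep result that we quote.

\begin{thm}[\cite{EM}, \cite{KM}, \cite{KRT}]\label{thm:KRT}
Let $s>\sqrt3/2$. Consider Coulomb gauge data for \eqref{eq:mkg} that satisfy the constraint equations and for which the norm
\[
\norm{\nabla_{t,x}(A_0,A_1,A_2,A_3,\phi)}_{H^{s-1}}+\norm{(A_1,A_2,A_3,\phi)}_{H^s}
\]
is finite. Such data have a global solution, and for each $t$ the map from the data to the solution at time $t$ is continuous in this norm. Smooth data give smooth solutions.
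\end{thm}

Smooth solutions obey finite speed of propagation, modulo gauge transformations. Let $\cD_0\subset\cD$ consist of the data that are gauge equivalent to data in $C_c^\infty$. The corresponding solutions are smooth, and $\phi$ and $F$ have compact support at each time. Since elements of $\cD$ need not have $\phi,A\in L^2$, we have to localize before applying Theorem~\ref{thm:KRT}.

\begin{lem}\label{lem:trunc}
Let $R\geq1$ and let $(A,E,\phi,\phi_1)$ satisfy \eqref{eq:data}, except possibly for $\dv A=0$. There are data $(A^R,E^R,\phi^R,\phi_1^R)$ of the same kind, supported in $\abs x\leq4R$ and equal to the given data in $\abs x\leq R$, with
\[
\norm{\ff^R-\ff}_{L^2}\lesssim\bigl\Vert\abs\ff+(\abs A+\abs\phi)/r\bigr\Vert_{L^2(r>R)}+R^{-1/4}.
\]
The truncation preserves smoothness. It is an affine map, bounded from $H^1\times L^2\times H^1\times L^2$ on $\{r<3R\}$ to the same space on $\BR^3$.
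\end{lem}

\begin{proof}
Let $\eta,\tilde\eta,\beta$ be fixed smooth real functions of $r/R$. Take $\eta=1$ for $r\leq R$ and $\eta=0$ for $r\geq2R$. Take $\tilde\eta=1$ for $r\leq2R$ and $\tilde\eta=0$ for $r\geq3R$. Let $\beta$ be supported in $3R<r<4R$, with $\int\beta^2r^2dr=R^3$. Put
\[
k(\omega)=\int_0^\infty\partial_r(\eta^2)E_r\,r^2dr,\qquad h(r,\omega)=\int_0^r\bigl(R^{-3}\beta^2k-\partial_s(\eta^2)E_r\bigr)s^2ds.
\]
Then $h$ is supported in $R\leq r\leq4R$, and $\norm k_\omega+\norm h_\omega\lesssim R^{1/2}\norm E_{L^2(R<r<2R)}$. Define
\[
A^R=\tilde\eta A,\quad E^R=\eta^2E+r^{-2}h\,\partial_r,\quad\phi^R=\eta\phi+R^{-3/4}\beta,\quad\phi_1^R=\eta\phi_1-iR^{-9/4}\beta k.
\]
Both $\dv E^R$ and $\Im(\phi^R\overline{\phi_1^R})$ equal $\eta^2\Im(\phi\overline{\phi_1})+R^{-3}\beta^2k$. Moreover $(\nabla+iA^R)\phi^R=\eta(\nabla+iA)\phi+\phi\nabla\eta+R^{-3/4}\nabla\beta$. The assertions follow.
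\end{proof}

By \eqref{eq:sobolev} and $\norm{\nabla A}_{L^2}=\norm B_{L^2}$, the functions $A,\phi$ are bounded in $H^1_{loc}$ on bounded subsets of $\cD$. Thus $\cD$ is sequentially closed under weak $L^2$ convergence of $\ff$. Along a weakly convergent sequence, $A$ and $\phi$ converge in $L^p_{loc}$ for $p<6$. The same is true of $A_0\in\dot H^1$, which is determined by $-\Delta A_0=\dv E$.

\begin{prop}\label{prop:cauchy}
The set $\cD_0$ is dense in $\cD$. If $S_n\in\cD_0$ and $\ff_n(0)$ converges weakly to $\ff(0)$, then $\ff_n(t)$ converges weakly for every $t$. The limit $\ff(t)$ depends only on $\ff(0)$, solves \eqref{eq:mkg} in distributions, and has constant energy. The resulting flow is continuous from $\cD$ to $C([-T,T];L^2)$ for every $T$.
\end{prop}

\begin{proof}
\emph{Density.} Truncate the data at a large radius and mollify them. The error in Gauss's law tends to zero in $L^{6/5}$, so it can be removed by adding to $E$ a smooth gradient that is small in $L^2$. Then truncate again. This gives $C_c^\infty$ data with $\ff_n\to\ff$ in $L^2$ and $A_n\to A$ in $\dot H^1$. The gauge functions $\chi_n$ that restore the Coulomb condition have $\nabla\chi_n\to0$ in $L^6$. With the normalization $\chi_n(0)=0$ they tend to zero locally uniformly, and so the convergence of $\ff_n$ is preserved.

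\emph{Weak limits.} By \eqref{eq:mkg}, the Bianchi identity and $D_0D_j\phi=D_jD_0\phi+iE_j\phi$, the derivatives $\partial_t\ff_n$ are bounded in $L^\infty_tW^{-1,3/2}_{loc}$. Hence a subsequence of $\ff_n$ converges weakly in $L^2$, locally uniformly in $t$. Each nonlinear term is a product of a weakly and a strongly convergent factor, so the limit is a solution.

\emph{The limit is unique.} Fix $R$ and $\sqrt3/2<s<1$. Truncate the data of $S_n$ at radius $R$ and put them in the Coulomb gauge by means of $\Delta^{-1}\dv A_n^R$. Call the resulting solution $S_n^R$. Its data converge in the norm of Theorem~\ref{thm:KRT}, to a limit that depends only on $\ff(0)$ and $R$. Indeed, $A_n^R$ and the new $\phi$ converge weakly in $H^1$, while $E_n^R$ and the new $\partial_t\phi$ converge weakly in $L^2$. All of these have supports in a fixed ball, so they converge strongly in $H^s$ and $H^{s-1}$ respectively. The new $A$, $\partial_tA$ and $\nabla A_0$ are obtained from $A_n^R$ and $E_n^R$ by Riesz transforms. Finally $\partial_tA_0=-\Delta^{-1}\dv J$ converges in $L^2$, because $J$ converges weakly in $L^{3/2}$ and is supported in the same ball.

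By Theorem~\ref{thm:KRT}, $S_n^R$ converges at each time to a limit determined by $\ff(0)$ and $R$. In $\{r<R-\abs t\}$, the solutions $S_n$ and $S_n^R$ differ by a gauge transformation $\chi_n$. Since $R$ is arbitrary, the field $F$ of any subsequential limit of $S_n$ is determined by $\ff(0)$, and then so is its Coulomb potential. It follows that the limit of $d\chi_n$ is determined. The limit of $\chi_n$ at $t=0$ is determined as well. Hence so are $\lim\chi_n$ and $\lim\phi_n$.

\emph{Energy and continuity.} We may compute $\ff(t)$ from a sequence that converges strongly at time $0$, and this gives $\cE(t)\leq\cE(0)$. Exchanging the roles of the two times gives equality. Weak convergence together with convergence of the norms is strong convergence. Hence $\ff\in C(\BR;L^2)$, and $\ff_n\to\ff$ in $C([-T,T];L^2)$ if the data converge strongly. The density of $\cD_0$ extends this to sequences in $\cD$.
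\end{proof}

\subsection{The gauge functions}\label{subsec:phases}

On the axis we define $A_0$ by its Newtonian potential,
\[
A_0(t,0)=\int_{\BR^3}\frac{\Im(\phi\overline{D_0\phi})(t,y)}{4\pi\abs y}\,dy.
\]
By \eqref{eq:sobolev} this is $O(\cE)$ and depends continuously on $\ff(t)\in\cD$. Consider next the integrals in $s$ from $0$ to $r$ in \eqref{eq:Theta} and \eqref{eq:Thetahat}, for fixed $t$. Their norms in $L^1_{loc}(dr\,d\omega)$ are bounded by integrals of $\abs A\abs x^{-2}$ over compact subsets of $\BR^{1+3}$ and of $\BR^3$ respectively. Since $\abs x^{-2}\in L^{4/3}_{loc}$, they are controlled by local $L^4$ norms of $A$. This shows that $\Theta$ and $\hat\Theta$ are well defined, and it gives the first part of the next lemma.

\begin{lem}\label{lem:phases}
Fix $t$. If $S_n\to S$ in $\cD$, then $\Theta_n(t)\to\Theta(t)$ and $\hat\Theta_n(t)\to\hat\Theta(t)$ in $L^1_{loc}(dr\,d\omega)$, and $X_t[S_n]\to X_t[S]$ in $\cH$. If $S_n\in\cD_0$ converges only weakly to $S$, then every weak limit point of $X_t[S_n]$ has the same norm as $X_t[S]$.
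\end{lem}

\begin{proof}
It remains to treat weak convergence. The second integral in \eqref{eq:Theta} still converges, because $A_n\to A$ in $L^4_{loc}$. The first one is uniformly Lipschitz in $u$. So along a subsequence, $\Theta_n(t)\to\Theta(t)+c(u)$ almost everywhere for some real function $c$. The weak limit of $X_t[S_n]$ is then $X_t[S]$ with its first component multiplied by $e^{ic}$.
\end{proof}

\section{Asymptotics at infinity}

We first treat solutions in $\cD_0$. For these we then prove a rate of weak convergence of $X_t$ that depends only on the distribution of energy. The section ends with the proof of Theorem~\ref{thm:main}(a) and a compactness result.

\subsection{Compactly supported solutions}

\begin{lem}\label{lem:conformal}
Every $S\in\cD_0$ is regular, with $\kappa=1/2$.
\end{lem}

\begin{proof}
Let $\phi$ and $F$ be supported in $r\leq R+\abs t$, and put $\tau=t+R+1$. The inversion $y=(-\tau,x)/(\tau^2-r^2)$ maps $\{\tau>r\}$ onto the backward cone $\{\abs{\vec y}<-y^0\}$. It takes $S$ to a solution of \eqref{eq:mkg} with the same one form $A$ and with scalar field $\tilde\phi=(\tau^2-r^2)\phi$. The hyperboloid $\tau^2-r^2=\tau$ is mapped onto the unit ball in $\{y^0=-1\}$. On the hyperboloid $\tau-r\to1/2$ at infinity, so $\tilde\phi$ and $F$ vanish near the boundary of this ball. After a gauge transformation the data on the ball are in $C_c^\infty$. By Theorem~\ref{thm:KRT} and finite speed of propagation, in a suitable gauge $\tilde\phi$ and $A$ are smooth on the compact set $\{-1\leq y^0\leq-\abs{\vec y}\}$.

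The inversion multiplies $\Lb$, $L$ and $e_B$ by $(\tau-r)^{-2}$, $(\tau+r)^{-2}$ and $(\tau^2-r^2)^{-1}$ respectively. Hence, on the support of the solution and in the future of the hyperboloid,
\[
\abs\ff\lesssim\jb v^{-1}\jb u^{-2},\qquad\abs\ft\lesssim\jb v^{-2}\jb u^{-1}.
\]
The rest of the support meets $\{u\geq-U\}$ in a bounded set. This proves \eqref{eq:regular} and shows that $\norm{\ft(t)}_{L^2}\to0$. The outgoing rays have endpoints in the compact set above. Therefore $X_t$ converges pointwise, and by dominated convergence it converges in $\cH$.
\end{proof}

\subsection{The flux at large distances}

For $U\geq1$ we consider two measures of the energy that lies away from the strip $\abs u\leq U$:
\[
\ep_0(U)=\frac12\int_{\abs x>U}\abs{\ff(0)}^2dx,\qquad\ep_T(U)=\cE-\norm{X_T}^2_{L^2(\abs u<U)}\quad(T>U).
\]

\begin{lem}\label{lem:tail}
Let $S\in\cD_0$, $R\geq10U$ and $\abs u\leq U$. Let $\ep$ be any one of the numbers $\ep_0(U)$, $\ep_T(U)$. Then on $C_u$
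\[
\int_{2R}^\infty r^2\norm{(D_L\phi,\alpha)}_\omega^2\,dr\lesssim\ep+\cE\,(U/R)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $0\leq\eta\leq1$ be a smooth function of $v/R$ that vanishes for $v\leq R$ and equals $1$ for $v\geq2R$. Then
\[
\partial^\mu(\eta\,Q_{\mu\nu}L^\nu)=-(\partial_v\eta)\,Q(L,\Lb)+\frac\eta r\bigl(\Re(D_L\phi\overline{D_{\Lb}\phi})+\rho^2+\sigma^2\bigr).
\]
In the strip $\abs u\leq U$ this is $O(r^{-1}\abs\ft\abs\ff)$, and it is supported where $r\sim t\gtrsim R$. We use \eqref{eq:flux} for $\ft$ and conservation of energy for $\ff$. By the Cauchy--Schwarz inequality, the integral of its absolute value over the strip is
\[
\lesssim(U\cE)^{1/2}\Bigl(\int_{t\gtrsim R}\cE\,t^{-2}dt\Bigr)^{1/2}\lesssim\cE(U/R)^{1/2}.
\]
Let $N(u;t_1,t_2)$ be the integral of $\eta\,Q(L,L)r^2\,dr\,d\omega$ over $C_u\cap\{t_1<t<t_2\}$. For $\abs u,\abs{u'}\leq U$ the divergence theorem gives
\begin{equation}\label{eq:strip}
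N(u;t_1,t_2)\leq N(u';t_1,t_2)+\sum_{j=1,2}\int_{t=t_j,\ \abs{t-r}\leq U}\eta\abs\ft^2dx+C\cE(U/R)^{1/2}.
\end{equation}
The boundary term vanishes for $t_j=0$ because of $\eta$. It vanishes for $t_j=\infty$ by Lemma~\ref{lem:conformal}. We have to bound $N(u;0,\infty)$.

The energy flux through $C_{-U}$ after a time $t\geq0$ is at most the energy outside $C_{-U}$ at time $t$. For $\ep=\ep_0(U)$ we therefore apply \eqref{eq:strip} on $(0,\infty)$ with $u'=-U$.

For $\ep=\ep_T(U)$, we apply \eqref{eq:strip} on $(0,T)$ with $u'=U$, and on $(T,\infty)$ with $u'=-U$. The energy in $\abs u>U$ at time $T$ is at most $\ep$, so the two fluxes on the right are $O(\ep)$. The boundary terms at time $T$ are $O(\ep)$ by \eqref{eq:split}.
\end{proof}

\subsection{Existence of the radiation field}

\begin{prop}\label{prop:transport}
Let $\zeta\in\cH$ be smooth and supported in $\abs u\leq U$. Let $S\in\cD_0$, and let $\ep$ be as in Lemma~\ref{lem:tail}. Then for $t'\geq t\geq100U^2$,
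\begin{equation}\label{eq:transport}
\abs{\jb{X_{t'}-X_t,\zeta}}\leq C\bigl(\ep^{1/2}+U^{1/4}t^{-1/8}\bigr).
\end{equation}
The constant $C$ depends only on $\zeta$ and on an upper bound for $\cE$.
\end{prop}

\begin{proof}
We work in the outgoing gauge, where $D_L=L$. The first component of $X_t$ differs from $\frac12D_{\Lb}(r\phi)$ by $\phi/2$, and $\norm\phi_\omega\lesssim(\cE/r)^{1/2}$. Pair \eqref{eq:null1} and \eqref{eq:null2} with $\zeta$ and move the angular derivatives onto $\zeta$. Integrating along $C_u$ from $r_0=t-u$, we get
\[
\abs{\jb{X_{t'}-X_t,\zeta}}\leq Ct^{-1/2}+C\sup_{\abs u\leq U}\int_{r_0}^\infty\norm{r\ft}_\omega\bigl(r^{-1}+\norm{\sA}_\omega+\norm\phi_\omega\bigr)dr.
\]
Take $R=t^{1/2}$, so that $R\geq10U$ and $r_0\geq2R$. By \eqref{eq:outgoing} and \eqref{eq:flux}, the function $r\sA$ equals $\int_{2R}^rs\alpha\,ds$ plus a term of size $O((R\cE)^{1/2})$ in $L^2(\BS^2)$. Hence \eqref{eq:hardy} gives
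\[
\int_{r_0}^\infty\bigl(\norm{\sA}_\omega^2+\norm\phi_\omega^2\bigr)dr\lesssim\frac{R\cE}t+\int_{2R}^\infty r^2\norm{(D_L\phi,\alpha)}_\omega^2\,dr.
\]
The claim follows from Lemma~\ref{lem:tail}, \eqref{eq:flux} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By Lemma~\ref{lem:phases} and the density of $\cD_0$, the estimate \eqref{eq:transport} with $\ep=\ep_0(U)$ holds for all $S\in\cD$. We have $\ep_0(U)\to0$ as $U\to\infty$, and $\norm{X_t}^2\leq\cE$. So $X_t$ has a weak limit $\cR(S)$, and $\norm{\cR(S)}^2\leq\cE$. By \eqref{eq:split}, equality holds if and only if $X_t$ converges strongly and $\norm{\ft(t)}_{L^2}\to0$.
\end{proof}

Since $\ep_0(U)\to0$ uniformly on compact subsets of $\cD$, the weak convergence of $X_t$ is uniform on such sets. Each $X_t$ is continuous on $\cD$, and we conclude that
\begin{equation}\label{eq:weakcont}
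S_n\to S\text{ in }\cD\quad\Longrightarrow\quad\cR(S_n)\rightharpoonup\cR(S)\text{ in }\cH.
\end{equation}
Let $\cD_{sc}$ be the set of solutions in $\cD$ that scatter. It contains $\cD_0$. On $\cD_{sc}$ we have $\norm{\cR}^2=\cE$, so $\cR:\cD_{sc}\to\cH$ is continuous in the strong topology.

\subsection{Compactness}

\begin{prop}\label{prop:compact}
Let $S_n\in\cD_0$ and $T_n\to\infty$. Suppose that $X_{T_n}[S_n]\to X$ in $\cH$ and $\cE(S_n)\to\norm X^2$. Then a subsequence of $S_n$ converges in $\cD$ to a solution that scatters to $X$.
\end{prop}

\begin{proof}
Passing to a subsequence, we may assume that $S_n$ converges weakly to some $S\in\cD$. The quantity $\ep_{T_n}(U)$ of $S_n$ tends to $\norm X^2_{L^2(\abs u>U)}$. Take $\zeta$ as in Proposition~\ref{prop:transport} and apply \eqref{eq:transport} with $t'=T_n$. This gives
\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}\abs{\jb{X-X_t[S_n],\zeta}}\leq C\bigl(\norm X_{L^2(\abs u>U)}+U^{1/4}t^{-1/8}\bigr).
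\end{equation}
By Lemma~\ref{lem:phases}, every weak limit point of $X_t[S_n]$ has norm at most $\cE(S)^{1/2}$. Letting $t\to\infty$ and then $U\to\infty$, we obtain $\abs{\jb{X,\zeta}}\leq\cE(S)^{1/2}\norm\zeta$. As $\zeta$ is arbitrary,
\[
\cE(S)\geq\norm X^2=\lim\cE(S_n).
\]
Hence $S_n\to S$ strongly and $\cE(S)=\norm X^2$. We may now replace $X_t[S_n]$ by $X_t[S]$ in \eqref{eq:limsup}. This shows that $\cR(S)=X$, and $S$ scatters by Theorem~\ref{thm:main}(a).
\end{proof}

As a consequence, $\cR:\cD_{sc}\to\cH$ is proper:
\begin{equation}\label{eq:proper}
\text{if $S_n\in\cD_{sc}$ and $\cR(S_n)\to X$, then a subsequence converges to some $S\in\cD_{sc}$ with $\cR(S)=X$.}
\end{equation}
To see this, choose $S_n'\in\cD_0$ within $1/n$ of $S_n$ and $T_n\geq n$ such that $\norm{X_{T_n}[S_n']-\cR(S_n)}\leq1/n$. Then apply Proposition~\ref{prop:compact} to $S_n'$.

\section{Existence of scattering states}

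\subsection{Estimates for the phase}

For $u<t$ define $\vartheta(u,t,\omega)=(\hat\Theta-\Theta)(t,(t-u)\omega)$, and put $\vartheta=0$ for $u\geq t$. The first component of $\hat X_t$ is $e^{i\vartheta}$ times that of $X_t$, and the second components agree. For a smooth solution, Stokes' theorem gives the gauge invariant formula
\begin{equation}\label{eq:stokes}
\vartheta(u,t,\omega)=\int_u^t\int_0^{t-u'}\rho(u'+r,r\omega)\,dr\,du'.
\end{equation}

\begin{lem}\label{lem:theta}
Let $S\in\cD_0$ and $T>0$. Let $\fm$ be a nonincreasing function such that
\begin{equation}\label{eq:majorant}
\int_{\abs x<r}\abs{\ff(T)}^2dx+r\norm{\phi(T,r\,\cdot)}_\omega^2\leq\fm(T-r)\quad\text{for all }r>0.
\end{equation}
By \eqref{eq:sobolev}, one may always take $\fm=C\cE$. For $u<t\leq T$ and $h>0$ we have
\begin{gather}
\int_{\abs x<t-u}\abs{\ff(t)}^2dx+(t-u)\norm{\phi(t,(t-u)\,\cdot)}_\omega^2\lesssim\fm(u),\label{eq:th0}\\
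\norm{\nabla_\omega\vartheta(u,t)}_\omega\lesssim\bigl((t-u)\fm(u)\bigr)^{1/2},\qquad
\norm{\vartheta(u,t)}_\omega\lesssim\bigl((t-u)\fm(u)\bigr)^{1/2}+(t-u)\fm(u),\label{eq:th1}\\
\norm{\vartheta(u+h,t)-\vartheta(u,t)}_\omega\lesssim(h\cE)^{1/2}+h\cE.\label{eq:th2}
\end{gather}
If $u\leq t/2$ and $0<t\leq t'\leq\min(2t,T)$, then
\begin{equation}\label{eq:th3}
\norm{\vartheta(u,t')-\vartheta(u,t)}_\omega\lesssim t^{-1/2}\int_u^{t/2}\fm^{1/2}du'+\bigl(t\,\fm(t/2)\bigr)^{1/2}+t\,\fm(t/2).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:flux} and \eqref{eq:hardy}, on $C_u$ we have
\begin{equation}\label{eq:cone}
\int_0^{T-u}\bigl(\norm{r\ft}_\omega^2+\norm\phi_\omega^2\bigr)dr\lesssim\fm(u).
\end{equation}
The first term in \eqref{eq:th0} is bounded by \eqref{eq:flux}. The second is bounded by integrating $\norm{D_L\phi}_\omega$ along $C_u$ from time $T$.

The gradient $\nabla_\omega\vartheta$ is the difference of the values of $r\sA$ in the two gauges. So \eqref{eq:outgoing}, \eqref{eq:radial} and the Cauchy--Schwarz inequality give the first bound in \eqref{eq:th1}. By \eqref{eq:stokes}, \eqref{eq:mean} and \eqref{eq:cone}, the spherical mean of $\vartheta(u,t)$ is $O((t-u)\fm(u))$. The second bound follows from the Poincar\'e inequality.

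On the part of $C_{u'}$ where $t\leq T$ and $r\geq r_0$, \eqref{eq:cone} gives $\int\norm\rho_\omega\,dr\lesssim(\fm(u')/r_0)^{1/2}$. Therefore, if $u\leq u_1<t\leq t'\leq T$, then
\[
\norm{\vartheta(u,t')-\vartheta(u,t)-\vartheta(u_1,t')+\vartheta(u_1,t)}_\omega\lesssim(t-u_1)^{-1/2}\int_u^{u_1}\fm^{1/2}du'.
\]
Taking $u_1=t/2$ and using \eqref{eq:th1}, we get \eqref{eq:th3}. If $t\leq u+2h$, then \eqref{eq:th2} follows directly from \eqref{eq:th1}. Otherwise it follows from \eqref{eq:th1} and the last inequality, applied with $u_1=u+h$ and with the two times $u+2h$ and $t$.
\end{proof}

\subsection{Construction of the approximate solutions}

The next lemma produces exact solutions that carry a prescribed radiation field at a finite time, up to a small error.

\begin{lem}\label{lem:app}
Let $X=(\Pi,\Lambda)$ be smooth and supported in $\abs u<U$, where $U\geq1$. Let $T\geq16U^2$. For each smooth real function $\theta$ on $[-U,U]\times\BS^2$ with $\sup_u\norm{\nabla_\omega\theta}_\omega\leq MT^{1/2}$, there is $S(\theta)\in\cD_0$ such that
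\begin{equation}\label{eq:app}
\norm{\hat X_T-(e^{i\theta}\Pi,\Lambda)}_{\cH}+\norm{\ft(T)}_{L^2}+\sup_rr^{1/2}\norm{\phi(T,r\,\cdot)}_\omega\leq C_X(1+M)T^{-1/4}.
\end{equation}
The fields $\phi(T)$ and $\ff(T)$ vanish for $r\leq T-U$. Up to a constant phase, $S(\theta)\in\cD$ depends continuously on $\theta\in C^1$.
\end{lem}

\begin{proof}
Let $\eta$ be a smooth function of $u/T^{1/2}$ that equals $1$ for $u\geq-T^{1/2}$ and vanishes for $u\leq-2T^{1/2}$. Put
\[
(\Psi,\mathcal B)(u,\omega)=-\eta\int_u^\infty(e^{i\theta}\Pi,\Lambda)\,du'.
\]
At time $T$, with $u=T-r$, take the data
\[
\phi=\frac\Psi r,\qquad\phi_1=\frac{\partial_u\Psi}r,\qquad A_r=0,\qquad\sA=\frac{\mathcal B}r,\qquad\slashed E=\frac{\partial_u\mathcal B}r,\qquad E_r=\frac h{r^2},
\]
where $h=\int_0^r\bigl(\Im(\Psi\overline{\partial_u\Psi})-\dv_\omega\partial_u\mathcal B\bigr)ds$. They satisfy Gauss's law, and they vanish for $r\leq T-U$. Their null components are
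\begin{gather*}
\tfrac r2D_{\Lb}\phi=\partial_u\Psi+\frac\Psi{2r},\qquad\tfrac r2\ab=\partial_u\mathcal B,\qquad rD_L\phi=-\frac\Psi r,\qquad\alpha=0,\\
r\sD\phi=\frac{(\nabla_\omega+i\mathcal B)\Psi}r,\qquad r\rho=\frac hr,\qquad r\sigma=\frac{\operatorname{curl}_\omega\mathcal B}r.
\end{gather*}
The functions $\Psi$, $\mathcal B$, $\nabla_\omega\mathcal B$ and $h$ are bounded by $C_X$, and $\norm{\nabla_\omega\Psi}_\omega\leq C_X(1+M)T^{1/2}$. The pair $(\Psi,\mathcal B)$ is supported where $\abs{r-T}\leq2T^{1/2}$. Hence, in $L^2(dr\,d\omega)$, the difference $\partial_u(\Psi,\mathcal B)-(e^{i\theta}\Pi,\Lambda)$ is $O(T^{-1/4})$. The term $\nabla_\omega\Psi/r$ is $O((1+M)T^{-1/4})$, and all remaining terms are $O(T^{-1/2})$.

Now apply Lemma~\ref{lem:trunc} with $R=2T$. This changes $\ff$ by $O(T^{-1/4})$ in $L^2$, and it keeps $A_r=0$. The added scalar field satisfies $r^{1/2}\norm\phi_\omega\lesssim T^{-1/4}$. Let $S(\theta)$ be the solution with the truncated data, written in the Coulomb gauge. Since $A_r=0$, the data agree with its radial gauge at time $T$ up to a constant phase. We choose the free constant phase of $S(\theta)$ so that they agree exactly. The continuity in $\theta$ follows from the formulas and Proposition~\ref{prop:cauchy}.
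\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(b)}

The compactness statement follows from \eqref{eq:proper}. For existence, let first $X=(\Pi,\Lambda)$ be smooth and supported in $\abs u<U$. Let $\mathcal K$ be the set of real $\theta\in C([-U,U];L^2(\BS^2))$ such that, for all $u$ and $u'$,
\[
\norm{\theta(u)}_\omega\leq MT,\qquad\norm{\nabla_\omega\theta(u)}_\omega\leq MT^{1/2},\qquad\norm{\theta(u)-\theta(u')}_\omega\leq M\abs{u-u'}^{1/2}.
\]
It is convex, and it is compact by the theorems of Rellich and Arzel\`a--Ascoli. By \eqref{eq:th1} and \eqref{eq:th2}, we can fix $M$, depending only on $U$ and $\norm X$, such that $\vartheta(\cdot,T)\in\mathcal K$ whenever $T\geq16U^2$ and the solution lies in $\cD_0$ and has energy at most $\norm X^2+1$.

For $\theta\in\mathcal K$ define a smooth function $P\theta$ as follows. Extend $\theta$ by its endpoint values in $u$, mollify it in $u$ at scale $T^{-2}$ with a nonnegative kernel, and apply the heat operator $\exp(T^{-2}\Delta_\omega)$. The map $P:\mathcal K\to C^1$ is continuous, and
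\[
\sup_u\norm{\nabla_\omega P\theta}_\omega\leq MT^{1/2},\qquad\sup_u\norm{P\theta-\theta}_\omega\lesssim MT^{-1/2}.
\]
By \eqref{eq:app} and \eqref{eq:split}, the energy of $S(P\theta)$ tends to $\norm X^2$ as $T\to\infty$, uniformly in $\theta\in\mathcal K$. Thus for large $T$ the map
\[
\theta\longmapsto\vartheta[S(P\theta)](\cdot,T)
\]
sends $\mathcal K$ to itself. It is continuous into $L^1$ by Lemmas~\ref{lem:app} and~\ref{lem:phases}. It is therefore continuous into $\mathcal K$, because $\mathcal K$ is compact. By Schauder's theorem it has a fixed point $\theta$. For the solution $S_T=S(P\theta)$, \eqref{eq:app} gives
\[
\norm{X_T[S_T]-X}_{\cH}\leq\norm{(e^{i(P\theta-\theta)}-1)\Pi}_{L^2}+C_X(1+M)T^{-1/4}\to0\quad\text{as }T\to\infty.
\]
By Proposition~\ref{prop:compact}, some solution scatters to $X$. Smooth compactly supported fields are dense in $\cH$, so the general case follows from \eqref{eq:proper}.\qed

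\subsection{Proof of Theorem~\ref{thm:timelike}}

Choose smooth fields $X^{(n)}$, supported in $\abs u<n$, that are within $1/n$ in $\cH$ of the restriction of $\partial_uY$ to $\abs u<n$. Let $S_n$ be the solution given by Lemma~\ref{lem:app} for $X^{(n)}$ and $\theta=0$, at a time $T_n\geq16n^2$ so large that the right-hand side of \eqref{eq:app} is at most $1/n$. Then
\[
\hat X_{T_n}[S_n]\to\partial_uY,\qquad\cE(S_n)\to\norm{\partial_uY}^2.
\]
The data of $S_n$ vanish for $u\geq n$. Hence all the $S_n$ satisfy \eqref{eq:majorant} at time $T_n$ with the same function $\fm$, given by
\[
\fm(u)^{1/2}=C\norm{\partial_uY}_{L^2(u'>u)}+C\jb{\max(u,0)}^{-1}.
\]
By \eqref{eq:dini}, $\int_1^\infty\fm^{1/2}u^{-1/2}du<\infty$. We sum \eqref{eq:th3} over dyadic intervals of time. For $U\geq1$, $\abs u\leq U$ and $2U\leq t\leq T_n$ this gives
\begin{equation}\label{eq:cauchytheta}
\norm{\vartheta_n(u,T_n)-\vartheta_n(u,t)}_\omega\leq C\int_{-U}^\infty\frac{\fm(u')^{1/2}}{\max(t,u')^{1/2}}\,du'.
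\end{equation}
The right-hand side does not depend on $n$, and it tends to zero as $t\to\infty$.

For fixed $t$, the functions $\vartheta_n(\cdot,t)$ form a precompact set in $L^2([-U,U]\times\BS^2)$, by \eqref{eq:th1} and \eqref{eq:th2}. By \eqref{eq:cauchytheta}, so do the functions $\vartheta_n(\cdot,T_n)$. We pass to a subsequence along which they converge in $L^2_{loc}$ to some $\vartheta_\infty$. Then
\[
X_{T_n}[S_n]\to X:=(e^{-i\vartheta_\infty}\partial_u\Phi,\ \partial_u\mathcal A).
\]
By Proposition~\ref{prop:compact}, a further subsequence converges to a solution $S$ that scatters to $X$. Letting $n\to\infty$ in \eqref{eq:cauchytheta} and using Lemma~\ref{lem:phases}, we see that the phase of $S$ satisfies $\vartheta(\cdot,t)\to\vartheta_\infty$ in $L^2_{loc}$. Therefore $\hat X_t[S]\to\partial_uY$ in $\cH$.

It remains to treat the undifferentiated fields. By \eqref{eq:radial}, which passes to the limit $S$,
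\[
r(\hat\phi,\hat{\sA})(t,r\omega)\big|_{r=t-u}=\int_u^tZ_t\,du',\qquad Z_t=-\hat X_t+\Bigl(\hat\phi+\frac r2e^{i\hat\Theta}D_L\phi,\ \frac r2\alpha\Bigr).
\]
Since $\norm{\ft(t)}_{L^2}\to0$ and $\norm\phi_\omega\lesssim r^{-1/2}$, we have $Z_t\to-\partial_uY$ in $L^2_{loc}(\BR\times\BS^2)$. The first component of $Z_t$ is $\partial_r(r\hat\phi)$, and
\[
\int_0^R\norm{\partial_r(r\hat\phi)}_\omega^2\,dr=\int_0^Rr^2\norm{\partial_r\hat\phi}_\omega^2\,dr+R\norm{\hat\phi(R\,\cdot)}_\omega^2.
\]
So \eqref{eq:th0} for $S_n$ gives, in the limit, $\norm{Z_t}^2_{L^2(u<u'<t)}\lesssim\fm(u)$. It follows that
\[
\int_{2^k}^t\norm{Z_t}_\omega\,du'\lesssim\sum_{j\geq k}2^{j/2}\fm(2^j)^{1/2},
\]
which tends to zero as $k\to\infty$, uniformly in $t$. Hence $\int_u^tZ_t\,du'\to-\int_u^\infty\partial_uY\,du'=Y(u)$ in $L^2(\BS^2)$, locally uniformly in $u$.\qed

\section{Uniqueness and asymptotic completeness}\label{sec:unique}

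\subsection{The relative energy estimate}

\begin{prop}\label{prop:relative}
Let $S'$ be a regular solution that scatters to $X'$. Let $S\in\cD_0$ and $U\geq1$. Write both solutions in the outgoing gauge. Then
\[
\sup_{t>-U}\int_{\abs x<t+U}\abs{\ff(t)-\ff'(t)}^2dx\leq C\norm{\cR(S)-X'}_{\cH}^2,
\]
where $C$ depends only on $S'$, on $U$, and on an upper bound for $\cE(S)$.
\end{prop}

\begin{proof}
We work in $\{u\geq-U\}$ and allow implicit constants the same dependence as $C$. Put
\[
p'=D'\phi',\quad\varphi=\phi-\phi',\quad a=A-A',\quad\xi=D\phi-p',\quad G=F-F',\quad\bg=(\xi,G)=\ff-\ff'.
\]
Let $\cG(u)=\norm{r\gt}^2_{C_u}$, which is bounded by \eqref{eq:flux}. All these fields are locally bounded, and they are smooth off the axis. So the axis contributes no boundary terms below.

\emph{Step 1: the energy identity.} Subtracting the equations for $S$ and $S'$ we get
\begin{gather*}
D^\mu\xi_\mu=-ia^\mu p'_\mu,\qquad
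D_\mu\xi_\nu-D_\nu\xi_\mu=iG_{\mu\nu}\phi+iF'_{\mu\nu}\varphi-i(a_\mu p'_\nu-a_\nu p'_\mu),\\
\partial^\nu G_{\mu\nu}=j_\mu:=\Im(\phi\overline{\xi_\mu})+\Im(\varphi\overline{p'_\mu}).
\end{gather*}
Let $Q[\bg]$ be the energy momentum tensor with $(D\phi,F)$ replaced by $(\xi,G)$. In its divergence, the two terms $\pm G_{\mu\nu}\Im(\phi\overline{\xi^\mu})$ cancel. What remains is
\[
\partial^\mu Q_{\mu\nu}[\bg]=a^\mu\Im\bigl(p'_\mu\overline{\xi_\nu}+p'_\nu\overline{\xi_\mu}-m_{\mu\nu}p'^\gamma\overline{\xi_\gamma}\bigr)-F'_{\mu\nu}\Im(\varphi\overline{\xi^\mu})+G_{\mu\nu}\Im(\varphi\overline{p'^\mu}).
\]
Since $a_L=0$, the vector $a^\mu$ equals $-\frac12a_{\Lb}L+\slashed a$. The contraction of the first bracket with $L$ and $\partial_t$ is $p'_L\overline{\xi_L}+\slashed p'\cdot\overline{\slashed\xi}$. Expanding the other terms in the null frame, we obtain
\begin{equation}\label{eq:error}
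\abs{\partial^\mu Q_{\mu0}[\bg]}\lesssim\abs{a_{\Lb}}\abs{\ft'}\abs\gt+(\abs{\slashed a}+\abs\varphi)\bigl(\abs{\ft'}\abs\bg+\abs{\ff'}\abs\gt\bigr).
\end{equation}

\emph{Step 2: the undifferentiated terms.} Let $w(s)=\jb s^{-1-\kappa}$. From \eqref{eq:regular} we have
\begin{equation}\label{eq:weights}
r\abs{\ff'}\lesssim w(u),\qquad r\abs{\ft'}\lesssim w(u)^{1/2}w(t)^{1/2},\qquad\int_0^\infty\norm{r\ft'}^2_{L^\infty(\BS^2)}dr\lesssim w(u)^2\quad\text{on }C_u.
\end{equation}
As $\xi_L=L\varphi$, it follows from \eqref{eq:outgoing} and \eqref{eq:hardy} that
\begin{equation}\label{eq:lower1}
\norm\varphi_{C_u}+\norm{\slashed a}_{C_u}\lesssim\cG(u)^{1/2}.
\end{equation}
We claim that on $C_u$
\begin{equation}\label{eq:lower2}
\norm{a_{\Lb}}_\omega\lesssim\norm{r\bg}_\omega+\cG(u)^{1/2}.
\end{equation}
The identities \eqref{eq:null2} and \eqref{eq:mean} hold for $G$ with the current $j$, and $a_{\Lb}=-2\int_0^r\rho[G]\,ds$. Thus the spherical mean of $a_{\Lb}$ is bounded by a multiple of
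\[
\norm\phi_{C_u}\norm{r\xi_L}_{C_u}+\norm\varphi_{C_u}\norm{rp'_L}_{C_u}\lesssim\cG(u)^{1/2}.
\]
Next let $g\in L^2(\BS^2)$ be real with mean zero, and let $\Delta_\omega f=g$. Then $\norm{\nabla_\omega f}_{L^4}\lesssim\norm g_\omega$. Integrate \eqref{eq:null2} from the axis and pair it with $\nabla_\omega f$. The term with ${}^*\nabla_\omega$ drops out, and we find
\[
\Bigl|\int_{\BS^2}a_{\Lb}\,g\,d\omega\Bigr|\lesssim\Bigl(\norm{r\ab[G]}_\omega+\int_0^\infty\norm{s\slashed j}_{L^{4/3}(\BS^2)}ds\Bigr)\norm g_\omega.
\]
By H\"older's inequality and the Sobolev inequality on $\BS^2$,
\[
\norm{s\slashed j}_{L^{4/3}}\lesssim\bigl(\norm\phi_\omega+\norm{s\sD\phi}_\omega\bigr)\norm{s\slashed\xi}_\omega+\norm\varphi_\omega\norm{s\slashed p'}_{L^\infty}.
\]
The integral of this in $s$ is $O(\cG(u)^{1/2})$, by \eqref{eq:flux}, \eqref{eq:hardy}, \eqref{eq:weights} and \eqref{eq:lower1}. This proves \eqref{eq:lower2}.

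\emph{Step 3: Gr\"onwall's inequality.} We insert \eqref{eq:weights}--\eqref{eq:lower2} into \eqref{eq:error} and use the Cauchy--Schwarz inequality. For every $t_0$ this gives
\[
\int_{C_u\cap\{t>t_0\}}\abs{\partial^\mu Q_{\mu0}[\bg]}\,r^2dr\,d\omega\lesssim w(u)\cG(u)+\int_{C_u\cap\{t>t_0\}}w(t)\abs\bg^2r^2dr\,d\omega.
\]
Let $e(t,u)=\int_{\abs x<t-u}\abs{\bg(t)}^2dx$, which is bounded, and let $\delta=\norm{\cR(S)-X'}^2$. Since both solutions scatter, $\frac12\norm{\bg(T)}_{L^2}^2\to\delta$ as $T\to\infty$. Apply the divergence theorem inside $C_u$ between the times $t_0\geq u$ and $T$, and let $T\to\infty$. We get
\[
e(t_0,u)+\int_{t_0-u}^\infty\norm{r\gt}_\omega^2\,dr\lesssim\delta+\int_u^\infty w(u')\cG(u')\,du'+\int_{t_0}^\infty w(t)e(t,u)\,dt.
\]
The weight $w$ is integrable. Gr\"onwall's inequality in $t_0$, followed by the choice $t_0=u$, therefore yields
\[
\sup_te(t,u)+\cG(u)\lesssim\delta+\int_u^\infty w(u')\cG(u')\,du'.
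\]
A second application of Gr\"onwall's inequality, this time in $u$, finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}

(a) By Theorem~\ref{thm:main}, some $S\in\cD$ scatters to $X$. Take any such $S$, and choose $S_n\in\cD_0$ with $S_n\to S$. Since $\cR$ is continuous on $\cD_{sc}$, we have $\cR(S_n)\to X$ in $\cH$. Proposition~\ref{prop:relative} and Lemma~\ref{lem:phases} then show that $(e^{i\Theta}D\phi,F)$ equals the corresponding pair of the regular solution. In the Coulomb gauge, $F$ determines $A$ and $\Theta$. Hence $\ff$ is determined, and so is $S$.

(b) By \eqref{eq:weakcont}, the nonnegative function $\cE-\norm{\cR}^2$ is upper semicontinuous on $\cD$. Its zero set $\cD_{sc}$ is therefore a $G_\delta$ set. For $X\in\cH$, let $d(X)$ be the diameter of the set of solutions that scatter to $X$. By \eqref{eq:proper}, $d$ is upper semicontinuous. Thus $\cH_*=\{d=0\}$ is a $G_\delta$ set, and so is $\cD_*=\cD_{sc}\cap\cR^{-1}(\cH_*)$.

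By part (a) and Lemma~\ref{lem:conformal}, $\cD_*$ contains $\cD_0$, so it is dense in $\cD$. The map $\cR:\cD_{sc}\to\cH$ is continuous and onto, so $\cH_*\supset\cR(\cD_0)$ is dense in $\cH$. Finally, $\cR:\cD_*\to\cH_*$ is a continuous bijection, and its inverse is continuous by \eqref{eq:proper}.\qed

\end{document}
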